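\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}

\title[Three consecutive eigenvalues]{Isoperimetric inequality for three consecutive eigenvalues on $\mathbb S^2$ and on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every metric of unit area on $\Sp$ satisfies the sharp inequality $\lambda_k^{-1}+\lambda_{k+1}^{-1}+\lambda_{k+2}^{-1}\ge 3/(8\pi k)$ for all $k\geq 1$. This extends Hersch's inequality to the whole spectrum and strengthens the bound $\lambda_k\le 8\pi k$. More generally, on any closed surface the harmonic mean of $\lambda_k,\lambda_{k+1},\lambda_{k+2}$ has the same supremum as $\lambda_k$, and this supremum is $8\pi k+O(\sqrt k)$.
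\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected surface, orientable or not. For a smooth metric $g$ on $M$ we write $A_g(M)$ for the area and
$$
0=\lambda_0<\lambda_1\le\lambda_2\le\dots
$$
for the eigenvalues of the Laplace--Beltrami operator. The isoperimetric problem for $\lambda_k$ asks for the value of
$$
\Lambda_k(M)=\sup_g\lambda_k(g)A_g(M).
$$

Hersch \cite{He} found $\Lambda_1(\Sp)=8\pi$, Nadirashvili \cite{N2} found $\Lambda_2(\Sp)=16\pi$, and Nadirashvili and Sire \cite{NS} found $\Lambda_3(\Sp)=24\pi$. Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP1} then showed that
\begin{equation}\label{knpp}
\Lambda_k(\Sp)=8\pi k\qquad(k\ge1),
\end{equation}
and that no smooth metric attains this value when $k\ge2$. For the projective plane, Karpukhin \cite{Ka} obtained
\begin{equation}\label{rp}
\Lambda_k(\RP)=8\pi k+4\pi\qquad(k\ge1).
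\end{equation}

For $k=1$, Hersch's theorem says more than \eqref{knpp}. It states that
$$
\frac1{\lambda_1}+\frac1{\lambda_2}+\frac1{\lambda_3}\ge\frac{3A_g(\Sp)}{8\pi}.
$$
Our main result is that this stronger form holds for every $k$.

\begin{theorem}\label{sphere}
For every smooth metric $g$ on $\Sp$ and every $k\ge1$,
$$
\frac1{\lambda_k}+\frac1{\lambda_{k+1}}+\frac1{\lambda_{k+2}}\ge\frac{3A_g(\Sp)}{8\pi k}.
$$
The constant is optimal for every $k$, and the inequality is strict for $k\ge2$.
\end{theorem}

Thus, at unit area, the constant $24\pi$ of \cite{NS} bounds the harmonic mean of $\lambda_3,\lambda_4,\lambda_5$. Equality is approached by metrics degenerating to $k$ round spheres of the same size. We deduce Theorem \ref{sphere} from \eqref{knpp}, which we use and do not reprove, and from the following inequality, which holds in every topology.

\begin{theorem}\label{general}
Let $g$ be a smooth metric of unit area on a closed connected surface $M$, and put $\nu_j=1/\lambda_j(g)$. For every $k\ge1$,
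$$
\nu_k+\nu_{k+1}+\nu_{k+2}\ \ge\ \frac3{\Lambda_k(M)}
+\frac{\sum_{k\le i<j\le k+2}(\nu_i-\nu_j)^2}{40\,(\nu_k+\nu_{k+1}+\nu_{k+2})}.
$$
In particular, the infimum of $\nu_k+\nu_{k+1}+\nu_{k+2}$ over such metrics equals $3/\Lambda_k(M)$.
\end{theorem}

Each known value of $\Lambda_k(M)$ therefore gives a sharp inequality of Hersch type. On $\RP$ the infimum is $3/(8\pi k+4\pi)$ for all $k$. On the torus, Nadirashvili's value $\Lambda_1=8\pi^2/\sqrt3$ \cite{N1} shows that the flat equilateral metric minimizes $\nu_1+\nu_2+\nu_3$ among all metrics of unit area. Berger \cite{Ber} had shown that it does not minimize $\nu_1+\dots+\nu_6$. For the value of $\Lambda_2$ on the torus see the preprint \cite{Pi}. The analogous statement for four eigenvalues fails for the round sphere and $k=1$. We have not tried to optimize the factor $1/40$.

For most surfaces $\Lambda_k(M)$ is unknown. Our last result extends \eqref{knpp} to all of them, up to terms of lower order in $k$.

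\begin{theorem}\label{genus}
Let $M$ be a closed connected surface and $b=2-\chi(M)$. For every $k\ge1$,
$$
\Lambda_k(M)\le 8\pi\big(\sqrt k+8\sqrt b\,\big)^2 .
$$
\end{theorem}

Colbois and El Soufi \cite{CE} proved that the supremum of $\lambda_k(g)A_g(M)$ over any conformal class is at least $8\pi k$. Hence
$$
\lim_{k\to\infty}\frac{\Lambda_k(M)}k=8\pi
$$
on every closed surface, and the same limit holds in each conformal class. The earlier bounds in genus $\gamma$ are $C(\gamma+1)k$ \cite{Ko}, $C(\gamma+k)$ \cite{Ha} and $8\pi k\lfloor(\gamma+3)/2\rfloor$ \cite{KNPP2}. They do not identify the leading coefficient when $\gamma\geq1$. A question of the same kind, in connection with the Cwikel--Lieb--Rozenblum inequality, is studied in \cite{W}.

The work closest to Theorems \ref{sphere} and \ref{general} concerns the bottom of the spectrum. Eddaoudi \cite{Ed} estimated sums of reciprocals by centering and folding. For $k=1$, Wang and Zeng obtained quadratic remainders in Hersch's inequality \cite{WZ1}, and the three-term inequality in conformal classes which admit a minimal immersion into a sphere by first eigenfunctions \cite{WZ2}. These proofs use explicit test functions. For $k\ge3$ we know of no earlier sharp bound for such sums.

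Our proof of Theorem \ref{general} is variational. Petrides \cite{P1} showed that critical metrics for combinations of eigenvalues correspond to minimal surfaces in ellipsoids. For a minimal surface in a round sphere, a coordinate carries at most one third of the energy (compare \cite[Lemma 2.6]{WZ2}). The new point is a version of this bound, with a gain, for the longest axis of an ellipsoid. Together with the Euler--Lagrange equation it forces $\lambda_k=\lambda_{k+1}=\lambda_{k+2}$ at a minimizer. Minimizers need not exist, so we work with almost minimizers. These are constructed in Section \ref{almost}, and Theorems \ref{sphere} and \ref{general} are proved in Section \ref{proofmain}. Theorem \ref{genus} is proved in Section \ref{proofgenus} by cutting $M$ at random into pieces to which \eqref{knpp} or \eqref{rp} applies.

We expect that the term of order $\sqrt{kb}$ in Theorem \ref{genus} can be removed. For the torus this would follow from the values conjectured by Kao, Lai and Osting \cite{KLO}.

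\subsection*{Conjecture} There is an absolute constant $C$ such that
$$
\Lambda_k(M)\le 8\pi k+C\,(2-\chi(M)).
$$

\section{Almost extremal metrics and maps into spheres}\label{almost}

The variational space used in this section, and the idea of producing almost harmonic, almost conformal maps from Ekeland's principle, are due to Petrides \cite{P2}. We give full proofs of the version we need.

Let $H=H^1(M)$. Given a smooth metric $g_0$ of unit area, with area element $dA_0$, put $\|f\|^2=\int(f^2+|df|_{g_0}^2)\,dA_0$. For a symmetric bilinear form $\beta$ on $H$ put $\|\beta\|=\sup_{\|f\|\le1}|\beta(f,f)|$. For $0\le\rho\in L^2(M)$ the form
$$
\beta_\rho(f,f')=\int ff'\rho\,dA_0
$$
is compact and depends continuously on $\rho$, because $H$ embeds compactly in $L^4$. Let $\cB$ be the norm closure of the set of $\beta_\rho$ with $\rho$ smooth, positive and of integral one. It is convex and contains $\beta_\rho$ for every probability density $\rho\in L^2$.

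By passing to the limit, each $\beta\in\cB$ is compact, satisfies $\beta(1,1)=1$, and has the following property for finite families in $H$:
$$
\sum f_if_i'\ge0\ \text{ a.e.}\quad\Longrightarrow\quad\sum\beta(f_i,f_i')\ge0 .
$$
So $\sum\beta(f_i,f_i')$ depends only on the function $\sum f_if_i'$, and does so linearly and monotonically. We denote it by $\int\sum f_if_i'\,d\beta$.

Let $\cG$ be the set of continuous metrics on $M$, with the complete distance
$$
d(g,g')=\sup_{v\ne0}\Big|\log\frac{g'(v,v)}{g(v,v)}\Big|.
$$
Write $E_g(f,f')=\int\langle df,df'\rangle_g\,dA_g$ and $E_g(f)=E_g(f,f)$, summing over components for vector valued functions. Then $E_{g'}(f)\le e^{d(g,g')}E_g(f)$. We give $\cG\times\cB$ the sum of the two distances. The space and its topology do not depend on $g_0$.

For $(g,\beta)\in\cG\times\cB$, let $\nu_1\ge\nu_2\ge\dots$ be the eigenvalues of the compact form $\beta(f,f)-\beta(f,1)^2$ on the Hilbert space $(H/\R,E_g)$. We always represent an eigenvector by the function $\varphi$ with $\beta(\varphi,1)=0$. If $\nu$ is its eigenvalue, then
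\begin{equation}\label{eigen}
\beta(\varphi,f)=\nu E_g(\varphi,f)\qquad\text{for all }f\in H.
\end{equation}
By the min-max principle each $\nu_j$ is continuous on $\cG\times\cB$. If $g$ is smooth and $\beta=\beta_\rho$ with $\rho$ smooth and positive, then $1/\nu_j$ is the $j$-th eigenvalue of the metric conformal to $g$ with area element $\rho\,dA_0$. Such pairs are dense, so
\begin{equation}\label{lower}
\nu_j(g,\beta)\ge\frac1{\Lambda_j(M)}\qquad\text{on }\cG\times\cB .
\end{equation}
The numbers $\Lambda_j(M)$ are finite \cite{Ko,Ha}. This also follows from Theorem \ref{genus}, whose proof uses nothing from this section except \eqref{lower} for $\Sp$ and $\RP$.

For $x=(x_1,x_2,x_3)\in(0,\infty)^3$ put $s=x_1+x_2+x_3$ and
$$
F(x)=s-\frac1{40s}\sum_{i<j}(x_i-x_j)^2=\frac{41}{40}\,s-\frac{3|x|^2}{40s}.
$$
This function is symmetric and homogeneous of degree one. Its partial derivatives are
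\begin{equation}\label{Fi}
F_i=\frac{41}{40}-\frac{6x_i}{40s}+\frac{3|x|^2}{40s^2}.
\end{equation}
Since $|x|^2\ge x_i^2$ and $t^2-2t\ge-1$, we have
\begin{equation}\label{Fbounds}
F_i\ge\frac{19}{20},\qquad \frac{19}{20}\,s\le F=\sum x_iF_i\le s.
\end{equation}

Fix $k\ge1$ and set
$$
\cF(g,\beta)=F(\nu_k,\nu_{k+1},\nu_{k+2}),\qquad m=\inf_{\cG\times\cB}\cF .
$$
By density, $m$ is also the infimum over smooth metrics of unit area. Below, $o(1)$ denotes a quantity tending to zero with $\eps$ at a rate which depends only on $M$ and $k$.

\begin{theorem}\label{maps}
For every $\eps\in(0,\frac12]$ there is a pair $(g,\beta)\in\cG\times\cB$ with $\cF(g,\beta)\le m+\eps^2$ and the following property. Put
$$
x_i=\nu_{k+i-1}(g,\beta),\qquad \ell_1=\frac1{x_1},\quad \ell_2=\frac1{x_2},\quad \ell_i=\frac1{x_3}\ \ (i\ge3),
$$
and evaluate $F$ and $F_i$ at $x=(x_1,x_2,x_3)$. If $x_1>x_3$, then there are $n\ge3$ and $U\in H^1(M;\R^{n+1})$, with $|U|=1$ almost everywhere, such that:
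\begin{enumerate}
\item[(i)] $E_g(U_1)=F_1/F+o(1)$ and $E_g(U)=(F_1+F_2+F_3)/F+o(1)$;
\item[(ii)] for all $\Psi\in H^1(M;\R^{n+1})$,
$$
\Big|E_g(U,\Psi)-\int\sum_i\ell_iU_i\Psi_i\,d\beta\Big|\le o(1)\Big(E_g(\Psi)+\int|\Psi|^2d\beta\Big)^{1/2};
$$
\item[(iii)] if $\sigma\pm\tau$, with $\tau\ge0$, are the eigenvalues of $\sum_i\ell_i^{-1}dU_i\otimes dU_i$ with respect to $g$, then $\int\tau\,dA_g=o(1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose the reference metric $g_0$ so that $\cF(g_0,\beta_1)\le m+\eps^2$, where $\beta_1$ corresponds to $\rho=1$. Ekeland's principle \cite{Ek} gives a pair $(g,\beta)$ within distance $\eps$ of $(g_0,\beta_1)$ such that $\cF(g,\beta)\le m+\eps^2$ and
\begin{equation}\label{ekeland}
\cF(g',\beta')\ge\cF(g,\beta)-\eps\big(d(g,g')+\|\beta-\beta'\|\big)
\end{equation}
for all $(g',\beta')$. Write $E=E_g$. We have $\|\beta\|\le2$ and $E(f)\le2\|f\|^2$. By \eqref{lower} and \eqref{Fbounds},
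\begin{equation}\label{compact}
\frac1{\Lambda_{k+2}(M)}\le x_3\le x_2\le x_1\le\frac{20}{19}(m+1).
\end{equation}
Assume from now on that $x_1>x_3$.

\medskip
\noindent{\it Step 1: the first variation.}
Let $h$ be a continuous field of $g$-symmetric trace-free endomorphisms of $T^*M$, and let $\|h\|_\infty$ be the maximum of its operator norm. Let $0\le\rho\in L^2$ and $\bar\rho=\int\rho\,dA_0$. For small $t\ge0$ define $g_t$ on covectors, and $\beta_t\in\cB$, by
$$
\langle\alpha,\alpha'\rangle_{g_t}=\langle e^{th}\alpha,\alpha'\rangle_g,\qquad
\beta_t=(1-t\bar\rho)\beta+t\beta_\rho .
$$
Then $dA_{g_t}=dA_g$. Since $\bar\rho=\beta_\rho(1,1)\le\|\beta_\rho\|$, the distance from $(g_t,\beta_t)$ to $(g,\beta)$ is at most $t(\|h\|_\infty+3\|\beta_\rho\|)$.

The forms defining the eigenvalues are analytic in $t$, so first order perturbation theory \cite[Chapter VII]{Kato} applies. If $\nu$ is a positive eigenvalue at $t=0$, the right derivatives $\nu_j'$ of those $\nu_j$ which equal $\nu$ are the eigenvalues, in decreasing order, of the quadratic form
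$$
q(\varphi)=\int\varphi^2\rho\,dA_0-\bar\rho\,\beta(\varphi,\varphi)-\nu\int\langle h\,d\varphi,d\varphi\rangle_g\,dA_g
$$
on the eigenspace of $\nu$, equipped with $E$.

Fix $E$-orthonormal eigenfunctions $\varphi_j$. Let $p\in\{1,2\}$ be the number of $x_i$ which exceed $x_3$, and let $Y$ be the eigenspace of $x_3$. If $x_1>x_2$, then $\nu_k'$ is the smallest eigenvalue of $q$ on its eigenspace, so $\nu_k'\le q(\varphi_k)$. If moreover $p=2$, then $\nu_{k+1}'=q(\varphi_{k+1})$. If $x_1=x_2$, then $F_1=F_2$ and $\nu_k',\nu_{k+1}'$ are the two smallest eigenvalues of $q$ on their eigenspace, so their sum is at most $q(\varphi_k)+q(\varphi_{k+1})$. Finally $F_2=F_3$ when $p=1$. In all cases,
\begin{equation}\label{derivative}
\frac d{dt}\Big|_{0^+}\cF(g_t,\beta_t)\le\max_T\Big[\sum_{i\le p}F_i\,q(\varphi_{k+i-1})+(3-p)F_3\operatorname{tr}(Tq|_Y)\Big],
\end{equation}
where $T$ ranges over the nonnegative symmetric operators of trace one on $Y$.

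Denote the bracket by $L(T;h,\rho)$. By \eqref{ekeland} and \eqref{derivative}, for each $(h,\rho)$ there is a $T$ with
\begin{equation}\label{minimax}
L(T;h,\rho)+\eps\big(\|h\|_\infty+3\|\beta_\rho\|\big)\ge0 .
\end{equation}
The left side is continuous, affine in $T$ and convex in $(h,\rho)$, and $T$ ranges over a compact convex set. By the minimax theorem \cite{Si}, a single $T$ satisfies \eqref{minimax} for all $(h,\rho)$.

Let $t_j$ be the eigenvalues of this $T$, and $\psi_j$ an $E$-orthonormal eigenbasis. Let $u=(u_1,\dots,u_n)$ consist of the functions $(F_i/F)^{1/2}\varphi_{k+i-1}$, $i\le p$, followed by the functions $((3-p)t_jF_3/F)^{1/2}\psi_j$. By \eqref{eigen} and \eqref{Fbounds},
\begin{equation}\label{equ}
E(u_i,f)=\ell_i\beta(u_i,f)\qquad\text{for all }f\in H,
\end{equation}
\begin{equation}\label{energyu}
E(u_1)=\frac{F_1}F,\qquad E(u)=\frac{F_1+F_2+F_3}F,\qquad\int|u|^2d\beta=1 .
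\end{equation}
After division by $F$, inequality \eqref{minimax} reads
\begin{multline}\label{EL}
\int(1-|u|^2)\rho\,dA_0+\int\sum_i\ell_i^{-1}\langle h\,du_i,du_i\rangle_g\,dA_g\\
\le\frac\eps F\big(\|h\|_\infty+3\|\beta_\rho\|\big).
\end{multline}
Take $\rho=0$ and the supremum over $\|h\|_\infty\le1$. This shows that the trace-free part of $\sum\ell_i^{-1}du_i\otimes du_i$ is $o(1)$ in $L^1(dA_g)$.

\medskip
\noindent{\it Step 2: a lower bound for $|u|$.}
Put $\eta=3\eps/F=o(1)$. We claim that there is $\theta\in H$ with
\begin{equation}\label{theta}
\|\theta\|^2\le\eta,\qquad|u|^2+\theta^2\ge1\quad\text{a.e.}
\end{equation}
Let $\mathcal C$ be the set of $f\in L^2$ such that $f\le\theta^2$ for some $\theta\in H$ with $\|\theta\|^2\le\eta$. It is closed, by weak compactness and Rellich's theorem. It is convex, because $\theta=(t\theta_1^2+(1-t)\theta_2^2)^{1/2}$ satisfies $\|\theta\|^2\le t\|\theta_1\|^2+(1-t)\|\theta_2\|^2$.

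If $1-|u|^2\notin\mathcal C$, the Hahn--Banach theorem gives $\rho\in L^2$ with
$$
\int(1-|u|^2)\rho\,dA_0>\sup_{f\in\mathcal C}\int f\rho\,dA_0 .
$$
Since $\mathcal C$ contains all nonpositive functions of $L^2$, we have $\rho\ge0$. The right side is then $\eta\|\beta_\rho\|$, which contradicts \eqref{EL} with $h=0$. This proves \eqref{theta}.

\medskip
\noindent{\it Step 3: projection to the sphere.}
Put
$$
v=(u,\theta),\qquad\omega=|v|\ge1,\qquad U=v/\omega,\qquad w=v-U=(\omega-1)U .
$$
All of these are of class $H^1$. Since $|w|^2\le\omega^2-1$, \eqref{energyu} gives
$$
\int|w|^2d\beta\le\int\theta^2d\beta\le2\eta .
$$
Since $U\cdot dU=0$, we have almost everywhere
$$
|dw|^2=|d\omega|^2+(\omega-1)^2|dU|^2\le|d\omega|^2+\omega(\omega-1)|dU|^2=\langle dv,dw\rangle .
$$
Integrating and using \eqref{equ}, we get
$$
E(w)\le\sum_{i\le n}\ell_i\beta(u_i,w_i)+E(\theta,w_{n+1})\le\ell_3\sqrt{2\eta}+\sqrt{2\eta E(w)} .
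$$
Hence $E(w)=o(1)$. Combined with \eqref{theta}, this gives
$$
E\big(U-(u,0)\big)+\int|U-(u,0)|^2d\beta=o(1),
$$
with a bound independent of $n$. Note that $E(u)\le\ell_3$ is bounded by \eqref{compact}. By the Cauchy--Schwarz inequality, (i) now follows from \eqref{energyu}, (ii) from \eqref{equ}, and (iii) from the last sentence of Step 1.
\end{proof}

\section{Proof of Theorems \ref{sphere} and \ref{general}}\label{proofmain}

The inequality of Theorem \ref{general} says that $m\ge3/\Lambda_k(M)$. We first bound the share of the energy carried by the first coordinate of the map $U$. We then show that this bound is compatible with Theorem \ref{maps}(i) only if $x_1-x_3$ tends to zero.

\subsection{The energy of the first coordinate}

\begin{lemma}\label{third}
The map $U$ of Theorem \ref{maps} satisfies
$$
E_g(U)-3E_g(U_1)\ge\frac{x_1-x_3}3\,E_g(U_1)^2-o(1).
$$
\end{lemma}

\begin{proof}
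Write $E=E_g$. The map $X=(\ell_i^{-1/2}U_i)_i$ takes values in the ellipsoid $\sum\ell_iX_i^2=1$. The image of $dX$ is orthogonal to the unit normal $\mathbf n$ of the ellipsoid, which is proportional to $(\ell_i^{1/2}U_i)_i$. Put
$$
\xi=\mathbf n_1^2=\frac{\ell_1U_1^2}{\sum_i\ell_iU_i^2},\qquad\text{so that}\qquad\frac{\ell_1}{\ell_3}U_1^2\le\xi\le1 .
$$

Let $a_i=|dX_i|^2$ and $\kappa=\sigma+\tau$, with $\sigma,\tau$ as in (iii). Thus $\kappa$ is the square of the operator norm of $dX$. The projection of the first basis vector to $\mathbf n^\perp$ has squared length $1-\xi$. Therefore, almost everywhere,
$$
a_1\le\kappa(1-\xi),\qquad a_2\le\kappa,\qquad\sum_ia_i=2\kappa-2\tau .
$$
It follows that $\sum_{i\ge3}a_i\ge\kappa\xi-2\tau$, and so
\begin{align*}
|dU|^2=\sum_i\ell_ia_i&\ge\ell_1\sum_ia_i+(\ell_3-\ell_1)\sum_{i\ge3}a_i\\
&\ge\kappa\big(2\ell_1+(\ell_3-\ell_1)\xi\big)-2\ell_3\tau .
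\end{align*}
Multiply by $1-\xi$, and use $\kappa(1-\xi)\ge a_1=|dU_1|^2/\ell_1$ and the lower bound for $\xi$. We obtain
\begin{equation}\label{pointwise}
(1-\xi)|dU|^2\ge2|dU_1|^2+\Big(1-\frac{\ell_1}{\ell_3}\Big)U_1^2|dU_1|^2-2\ell_3\tau .
\end{equation}

To integrate this we apply (ii) to the three maps
$$
(U_1,0,\dots,0),\qquad\xi U,\qquad(U_1^3,0,\dots,0).
$$
Each has length at most one. Each is a Lipschitz function of $U$ on the unit sphere, with a constant depending only on $\ell_3/\ell_1$. By \eqref{compact} and (i), the error in (ii) is therefore $o(1)$ in each case. The first map gives
$$
E(U_1)=\ell_1\int U_1^2\,d\beta+o(1).
$$
For the second, $\langle dU,d(\xi U)\rangle=\xi|dU|^2$ and $\xi\sum\ell_iU_i^2=\ell_1U_1^2$. Hence
$$
\int\xi|dU|^2dA_g=\ell_1\int U_1^2\,d\beta+o(1)=E(U_1)+o(1).
$$
The third, with the Cauchy--Schwarz inequality for $\beta$ and $\beta(1,1)=1$, gives
$$
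3\int U_1^2|dU_1|^2dA_g=\ell_1\int U_1^4\,d\beta+o(1)\ge\frac{E(U_1)^2}{\ell_1}-o(1).
$$
Integrating \eqref{pointwise} and using (iii), we conclude that
$$
E(U)-E(U_1)\ge2E(U_1)+\frac13\Big(\frac1{\ell_1}-\frac1{\ell_3}\Big)E(U_1)^2-o(1).\qedhere
$$
\end{proof}

\subsection{Merging of the eigenvalues and proof of Theorem \ref{general}}

Apply Theorem \ref{maps} along a sequence $\eps\to0$. By \eqref{compact} we may assume that the triples $(x_1,x_2,x_3)$ converge in $(0,\infty)^3$. We now write $x$ for the limit. It satisfies $F(x)=m$ and, by \eqref{lower}, $x_1\ge1/\Lambda_k(M)$.

Suppose that $x_1>x_3$. Then the maps $U$ exist for all small $\eps$ in the sequence. Insert (i) in Lemma \ref{third}, pass to the limit and multiply by $F$. With \eqref{Fbounds} this gives
$$
F_2+F_3-2F_1\ge\frac{F_1^2}{3F}\,(x_1-x_3)\ge\frac{361}{1200}\,\frac{x_1-x_3}s .
$$
On the other hand, \eqref{Fi} gives
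$$
F_2+F_3-2F_1=\frac6{40}\,\frac{2x_1-x_2-x_3}s\le\frac{360}{1200}\,\frac{x_1-x_3}s .
$$
These inequalities are incompatible. So $x_1=x_2=x_3$, and
$$
m=F(x)=3x_1\ge\frac3{\Lambda_k(M)} .
$$
This is the inequality of Theorem \ref{general}. The value of the infimum follows, since $\nu_k+\nu_{k+1}+\nu_{k+2}\le3\nu_k$ and $\inf\nu_k=1/\Lambda_k(M)$. \qed

\subsection*{Proof of Theorem \ref{sphere}}
By scaling we may assume $A_g(\Sp)=1$. The inequality and its optimality follow from Theorem \ref{general} and \eqref{knpp}. If equality holds, the remainder in Theorem \ref{general} vanishes, so $\lambda_k=\lambda_{k+1}=\lambda_{k+2}=8\pi k$. Then $g$ attains $\Lambda_k(\Sp)$, which by \cite{KNPP1} is impossible for $k\ge2$. \qed

\section{Proof of Theorem \ref{genus}}\label{proofgenus}

By \eqref{knpp} and \eqref{rp} we may assume $b\ge2$. Fix a smooth metric $g$ on $M$ and put
$$
\lambda=\lambda_k(g),\qquad Q(f)=\int\big(|df|_g^2-\lambda f^2\big)dA_g .
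$$
For an open set $\Omega\subset M$, let $N(\Omega)$ be the largest dimension of a subspace of $H^1_0(\Omega)$ on which $Q$ is negative definite. At most $k$ eigenvalues, including $\lambda_0$, are smaller than $\lambda$. Hence
\begin{equation}\label{additive}
\sum_iN(\Omega_i)\le k\qquad\text{for disjoint open sets }\Omega_i .
\end{equation}
We first bound $-Q$ on cut-off functions supported in a piece of simple topology. We then divide $M$ into such pieces.

\subsection{An estimate on subdomains}

The next lemma is in the spirit of \cite{GNS}, where lower bounds for the number of negative eigenvalues are reduced to the case of nonnegative potentials. We put $\Lambda_0=0$.

\begin{lemma}\label{local}
Let $\Omega\subset M$ be open and diffeomorphic to an open subset of a closed connected surface $\Sigma$. If $\zeta:M\to[0,1]$ is Lipschitz and vanishes outside $\Omega$, then
$$
-Q(\zeta)\le\Lambda_{N(\Omega)}(\Sigma).
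$$
\end{lemma}

\begin{proof}
Replacing $\zeta$ by $(\zeta-t)_+$ and letting $t\to0$, we may assume that $\zeta$ is supported in an open set $\Omega'\Subset\Omega$. We regard $\Omega'$ as a subset of $\Sigma$ and extend $g|_{\Omega'}$ to a smooth metric on $\Sigma$. All integrals below refer to this metric.

For an integer $p\ge2$, let $f$ minimize the coercive functional
$$
J(f)=Q(f)+\frac\lambda p\int f^{2p}
$$
on $H^1_0(\Omega')$. The function $t^{2p}/p-t^2$ increases for $t\ge1$, so we may replace $f$ by $\min(|f|,1)$ and assume $0\le f\le1$. Put $V=\lambda f^{2p}$, extended by zero to $\Sigma$. Testing the Euler--Lagrange equation with $f\varphi^2$, where $\varphi\in C^\infty(\Sigma)$, gives
\begin{equation}\label{ground}
Q(f\varphi)=\int\big(f^2|d\varphi|^2-V\varphi^2\big)\le\int_\Sigma\big(|d\varphi|^2-V\varphi^2\big).
\end{equation}
Taking $\varphi=1$ we find
$$
\int V=-Q(f)\ge-J(f)\ge-J(\zeta)\ge-Q(\zeta)-\frac{\lambda A_g(M)}p .
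$$

Since $p$ is arbitrary, it remains to show that $\int V\le\Lambda_N(\Sigma)$, where $N=N(\Omega)$. Suppose not. Then the last form in \eqref{ground} is negative definite on a space of dimension $N+1$. For $N=0$ take the constants. For $N\ge1$ apply \eqref{lower} on $\Sigma$ to the density $V/\int V$, and take the span of the constants and the first $N$ eigenfunctions. By approximation we may assume that this space consists of smooth functions. By \eqref{ground}, multiplication by $f$ maps it injectively onto a subspace of $H^1_0(\Omega)$ on which $Q$ is negative definite. This contradicts the definition of $N$.
\end{proof}

\subsection{Random decomposition of the surface}

Let $\hat g$ be a metric of constant curvature conformal to $g$. We take it flat of area $4\pi$ if $b=2$, and of curvature $-1$ if $b>2$. In both cases its area $\hat A$ is at most $2\pi b$. From now on balls and distances refer to $\hat g$. Put $r=0.44$, so that $\sinh 2r<1$.

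\begin{lemma}\label{balls}
Every ball $B(y,r)\subset M$ is diffeomorphic to an open subset of $\RP$.
\end{lemma}

\begin{proof}
Let $z$ be a lift of $y$ to the universal cover $\widetilde M$. Call a nontrivial deck transformation short if it moves $z$ by less than $2r$, and let $\Gamma$ be the group generated by the short ones. The image of $B(z,r)$ in $\widetilde M/\Gamma$ projects bijectively onto $B(y,r)$. It suffices to show that the short transformations preserve a common geodesic. Indeed, $\Gamma$ then acts freely and discretely on a line, so it is trivial or infinite cyclic. Hence $\widetilde M/\Gamma$ is a plane, an open annulus or an open M\"obius band, and each of these embeds in $\RP$.

In the hyperbolic case we use \cite[Theorem 8.3.1]{Be}: if two elements of a purely hyperbolic group of orientation preserving isometries generate a non-elementary group, then their displacements $d_1,d_2$ at any point satisfy $\sinh(d_1/2)\sinh(d_2/2)\ge1$. The squares of two short transformations preserve orientation and move $z$ by less than $4r$. So they generate an elementary group and have the same axis. A hyperbolic translation or glide reflection has the same axis as its square, which settles this case.

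On the torus, the product of the lengths of two independent lattice vectors is at least $4\pi$. So all short translations are parallel.

For the Klein bottle, the deck group is generated by $(t_1,t_2)\mapsto(t_1+a,-t_2)$ and $(t_1,t_2)\mapsto(t_1,t_2+2c)$, with $2ac=4\pi$. Thus $a>2r$ or $c>2r$. If $a>2r$, only vertical translations can be short. If $c>2r$, the short translations are horizontal, and the axis of a short glide reflection is a line $t_2\in c\mathbb Z$ at distance less than $r$ from $z$. There is at most one such line.
\end{proof}

We now use a random partition of the type introduced in \cite{CKR}. Random partitions were applied to eigenvalue bounds in \cite{KLPT}. Let $y_1,y_2,\dots$ be independent points of $M$, uniformly distributed with respect to the area of $\hat g$. Put
$$
\Omega_i=B(y_i,r)\setminus\bigcup_{j<i}\overline{B(y_j,r)},\qquad
\delta(y)=\max_i\operatorname{dist}(y,M\setminus\Omega_i).
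$$
The sets $\Omega_i$ are open and disjoint. Almost surely finitely many of the balls cover $M$, so only finitely many $\Omega_i$ are nonempty. The function $\delta$ is $1$-Lipschitz.

\begin{lemma}\label{padding}
For every $y\in M$ and $t>0$ we have $\mathbb P(\delta(y)<t)\le C_0t$, where $C_0=9.25$.
\end{lemma}

\begin{proof}
Since $C_0r>1$, we may assume $t<r$. Consider the first point $y_i$ which falls in $B(y,r+t)$. It is uniformly distributed in this ball. If it lies in $B(y,r-t)$, then $B(y,t)\subset\Omega_i$, and so $\delta(y)\ge t$. The curvature is at least $-1$, so the Bishop--Gromov inequality gives
$$
\mathbb P(\delta(y)\ge t)\ge\frac{\sinh^2\frac{r-t}2}{\sinh^2\frac{r+t}2}=\Big(\frac{1-\alpha}{1+\alpha}\Big)^2\ge1-4\alpha,
\qquad\alpha=\frac{\tanh(t/2)}{\tanh(r/2)} .
$$
Finally, $4\alpha\le2t\coth(0.22)<9.25\,t$.
\end{proof}

\subsection*{Proof of Theorem \ref{genus}}
For $\eps>0$ let
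$$
\zeta=\sin\big(\min(\delta/\eps,\pi/2)\big).
$$
Then $|d\zeta|_{\hat g}^2\le\eps^{-2}(1-\zeta^2)$ almost everywhere. By Lemma \ref{padding} and an integration by parts, for every $y\in M$,
\begin{align*}
\mathbb E\big(1-\zeta(y)^2\big)&=-\int_0^{\pi\eps/2}\mathbb P(\delta(y)<t)\,\frac d{dt}\cos^2\frac t\eps\,dt\\
&\le C_0\int_0^{\pi\eps/2}\cos^2\frac t\eps\,dt=\frac{\pi C_0\eps}4 .
\end{align*}
Put $\bar\lambda=\lambda A_g(M)$. The Dirichlet integral is conformally invariant, so
\begin{equation}\label{mean}
\mathbb E\big(-Q(\zeta)\big)\ge\bar\lambda-\frac{\pi C_0}4\Big(\bar\lambda\eps+\frac{\hat A}\eps\Big).
\end{equation}

By Lemma \ref{balls} each $\Omega_i$ embeds in $\RP$. If it is orientable, the embedding lifts to $\Sp$. At most $b$ of the $\Omega_i$ are non-orientable. Indeed, each of these contains a one-sided closed curve. Disjoint one-sided curves are orthonormal for the intersection form modulo $2$, so they are independent in $H_1(M;\mathbb Z/2)$, which has dimension $b$.

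Apply Lemma \ref{local} to each of the Lipschitz functions $\zeta\mathbf 1_{\Omega_i}$ and add the results. By \eqref{knpp}, \eqref{rp} and \eqref{additive}, almost surely
$$
-Q(\zeta)\le8\pi\sum_iN(\Omega_i)+4\pi b\le8\pi k+4\pi b .
$$
Compare this with \eqref{mean} for $\eps=(\hat A/\bar\lambda)^{1/2}$. We get
$$
\bar\lambda\le8\pi k+4\pi b+\frac{\pi C_0}2\sqrt{\bar\lambda\hat A}.
$$
Since $\hat A\le2\pi b$, it follows that
\begin{align*}
\sqrt{\bar\lambda}&\le\sqrt{8\pi k+4\pi b}+\frac{\pi C_0}2\sqrt{2\pi b}\\
&\le\sqrt{8\pi}\,\Big(\sqrt k+\Big(\frac1{\sqrt2}+\frac{\pi C_0}4\Big)\sqrt b\Big).
\end{align*}
The coefficient $1/\sqrt2+\pi C_0/4$ is less than $8$, and the theorem follows. \qed

\begin{thebibliography}{KNPP22}

\bibitem[Bea83]{Be} A. F. Beardon, \emph{The geometry of discrete groups}, Graduate Texts in Mathematics 91, Springer, 1983.

\bibitem[Ber73]{Ber} M. Berger, Sur les premi\`eres valeurs propres des vari\'et\'es riemanniennes, \emph{Compositio Math.} 26 (1973).

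\bibitem[CKR05]{CKR} G. Calinescu, H. Karloff and Y. Rabani, Approximation algorithms for the $0$-extension problem, \emph{SIAM J. Comput.} 34 (2005).

\bibitem[CES03]{CE} B. Colbois and A. El Soufi, Extremal eigenvalues of the Laplacian in a conformal class of metrics: the ``conformal spectrum'', \emph{Ann. Global Anal. Geom.} 24 (2003).

\bibitem[Edd25]{Ed} M. Eddaoudi, Lower bounds for the sum of the reciprocals of eigenvalues of bounded domains in $\mathbb R^n$, spheres, and closed orientable surfaces, arXiv:2502.13089.

\bibitem[Eke74]{Ek} I. Ekeland, On the variational principle, \emph{J. Math. Anal. Appl.} 47 (1974).

\bibitem[GNS16]{GNS} A. Grigor'yan, N. Nadirashvili and Y. Sire, A lower bound for the number of negative eigenvalues of Schr\"odinger operators, \emph{J. Differential Geom.} 102 (2016).

\bibitem[Has11]{Ha} A. Hassannezhad, Conformal upper bounds for the eigenvalues of the Laplacian and Steklov problem, \emph{J. Funct. Anal.} 261 (2011).

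\bibitem[Her70]{He} J. Hersch, Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes, \emph{C. R. Acad. Sci. Paris S\'er. A-B} 270 (1970).

\bibitem[KLO17]{KLO} C.-Y. Kao, R. Lai and B. Osting, Maximization of Laplace--Beltrami eigenvalues on closed Riemannian surfaces, \emph{ESAIM Control Optim. Calc. Var.} 23 (2017).

\bibitem[Kar21]{Ka} M. Karpukhin, Index of minimal spheres and isoperimetric eigenvalue inequalities, \emph{Invent. Math.} 223 (2021).

\bibitem[KNPP21]{KNPP1} M. Karpukhin, N. Nadirashvili, A. V. Penskoi and I. Polterovich, An isoperimetric inequality for Laplace eigenvalues on the sphere, \emph{J. Differential Geom.} 118 (2021).

\bibitem[KNPP22]{KNPP2} M. Karpukhin, N. Nadirashvili, A. V. Penskoi and I. Polterovich, Conformally maximal metrics for Laplace eigenvalues on surfaces, \emph{Surveys in Differential Geometry} 24, International Press, 2022.

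\bibitem[Kat76]{Kato} T. Kato, \emph{Perturbation theory for linear operators}, second edition, Springer, 1976.

\bibitem[KLPT11]{KLPT} J. A. Kelner, J. R. Lee, G. N. Price and S.-H. Teng, Metric uniformization and spectral bounds for graphs, \emph{Geom. Funct. Anal.} 21 (2011).

\bibitem[Kor93]{Ko} N. Korevaar, Upper bounds for eigenvalues of conformal metrics, \emph{J. Differential Geom.} 37 (1993).

\bibitem[Nad96]{N1} N. Nadirashvili, Berger's isoperimetric problem and minimal immersions of surfaces, \emph{Geom. Funct. Anal.} 6 (1996).

\bibitem[Nad02]{N2} N. Nadirashvili, Isoperimetric inequality for the second eigenvalue of a sphere, \emph{J. Differential Geom.} 61 (2002).

\bibitem[NS17]{NS} N. Nadirashvili and Y. Sire, Isoperimetric inequality for the third eigenvalue of the Laplace--Beltrami operator on $\mathbb S^2$, \emph{J. Differential Geom.} 107 (2017).

\bibitem[Pet23]{P1} R. Petrides, Extremal metrics for combinations of Laplace eigenvalues and minimal surfaces into ellipsoids, \emph{J. Funct. Anal.} 285 (2023).

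\bibitem[Pet24]{P2} R. Petrides, Geometric spectral optimization on surfaces, arXiv:2410.13347.

\bibitem[Pig26]{Pi} A. Pigazzini, The Kao--Lai--Osting conjecture for the second Laplace eigenvalue on Riemannian two-tori, arXiv:2611.31024.

\bibitem[Sio58]{Si} M. Sion, On general minimax theorems, \emph{Pacific J. Math.} 8 (1958).

\bibitem[WZ26a]{WZ1} Z. Wang and Q. Zeng, Improvements of classical eigenvalue inequalities I: quantitative Hersch-deficit and the joint spectral range on the two-sphere, arXiv:2609.32443.

\bibitem[WZ26b]{WZ2} Z. Wang and Q. Zeng, Improvements of classical eigenvalue inequalities II: sharp reciprocal sums of minimal immersions, arXiv:2612.05232.

\bibitem[arX26]{W} \emph{A Weyl law for conformal eigenvalues and Cwikel--Lieb--Rozenblum inequalities on manifolds}, preprint, arXiv:2612.12858.

\end{thebibliography}

\end{document}
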